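\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gw}{\mathfrak{w}}

\begin{document}

\title[Complete pivoting on random matrices]{Complete pivoting on random matrices -- the square root law for the growth factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Gaussian elimination with complete pivoting on an $N\times N$ random matrix. If the entries are i.i.d.\ copies of a non-constant sub-Gaussian variable, we show that the growth factor is $N^{1/2+o(1)}$, both with probability tending to one and in expectation. This is the law observed numerically by Trefethen and Schreiber in 1990. To our knowledge no polynomial bound was known, even for Gaussian entries. We also show that adding noise of size $N^{-\gamma}$ to any matrix of norm at most one brings the growth factor down to $N^{O(\log\log N)}$, whereas the worst case is $N^{\Theta(\log N)}$. Both results come from a general estimate on the singular values of adaptively chosen submatrices. It is proved by separating the small singular values from the large ones and letting the noise in the next rows and columns lift the small ones.
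\end{abstract}

\maketitle

\section{Introduction}
Let $A$ be a real $N\times N$ matrix. Gaussian elimination with \emph{complete pivoting} builds sets of rows $I_0\subset I_1\subset\cdots$ and of columns $J_0\subset J_1\subset\cdots$, starting from $I_0=J_0=\emptyset$. After $s$ steps it forms the Schur complement
\begin{equation}\label{eq:schur}
A^{(s)}:=A_{I_s^c,J_s^c}-A_{I_s^c,J_s}\,(A_{I_s,J_s})^{-1}A_{I_s,J_s^c}.
\end{equation}
If $A^{(s)}$ is zero or empty, the procedure stops. Otherwise it finds an entry of $A^{(s)}$ of largest modulus $p_{s+1}$, and adds the row and the column of that entry to $I_s$ and $J_s$. Ties are broken by an ordering of the $N^2$ positions which is fixed in advance. The \emph{growth factor}
\[
g(A):=\max_k p_k/p_1,\qquad g(0):=1,
\]
governs the backward error of the algorithm \cite{Wil}.

From experiments with several distributions, Trefethen and Schreiber \cite{TS} found that for random matrices the growth under complete pivoting is about $N^{1/2}$. We prove that $1/2$ is the correct exponent. Earlier work is reviewed in subsections \ref{sub:worst} and \ref{sub:previous}.

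\subsection{Main results}
Call a random matrix a \emph{noise matrix} if its entries are independent, real, of mean zero and variance one, and have sub-Gaussian norm at most $K$. The number $K$ is fixed throughout.

Our first result says that, apart from $O(\log N)$ exceptions, the singular values of the pivot blocks obey nearly the same lower bounds as those of a submatrix fixed in advance. We state it here in its simplest form. Theorem \ref{thm:select} allows a deterministic part and more general ways of choosing the blocks.

\begin{theorem}\label{thm:blocks}
Apply complete pivoting to an $N\times N$ noise matrix $X$. With probability at least $1-e^{-c\log^2N}$, for all $s$ and all $C\log N\le i\le s$, the $i$-th smallest singular value of $X_{I_s,J_s}$ is at least
\[
\frac{i}{\sqrt N\,(\log N)^{C}}.
\]
Here $c,C>0$ depend only on $K$.
\end{theorem}

Our second result is the square root law. The entries may be discrete and need not be centered.

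\begin{theorem}\label{thm:iid}
Let $A_N$ be an $N\times N$ matrix of i.i.d.\ copies of a non-constant real sub-Gaussian variable. There are $c,C>0$, depending only on its law, such that the following hold for all large $N$.\\
a) With probability at least $1-C/N$,
\[
c\sqrt{N/\log N}\le g(A_N)\le \sqrt N\,e^{C(\log\log N)^2}.
\]
The same two bounds hold for $\E\,g(A_N)$. In particular $\E\,g(A_N)=N^{1/2+o(1)}$.\\
b) For every $\alpha>1/2$ there is $c_\alpha>0$ such that, for all large $N$,
\[
\P\big(g(A_N)\ge N^\alpha\big)\le\exp\big(-e^{c_\alpha\sqrt{\log N}}\big).
\]
\end{theorem}

The third result concerns polynomially small perturbations of an arbitrary matrix.

\begin{theorem}\label{thm:smooth}
Fix $\gamma>0$. Let $M_N$ be deterministic with $\|M_N\|\le1$, and let $X_N$ be an $N\times N$ noise matrix. There are $c,C>0$, depending only on $\gamma$ and $K$, such that for all large $N$,
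\[
\P\big(g(M_N+N^{-\gamma}X_N)>N^{C\log\log N}\big)\le e^{-c\log^4N}.
\]
\end{theorem}

The upper bounds in Theorems \ref{thm:iid} and \ref{thm:smooth} are special cases of Theorem \ref{thm:growth}.

\begin{remark}
Theorem \ref{thm:iid} determines the exponent but not the exact order of $g(A_N)$, and we do not claim that Theorem \ref{thm:smooth} is optimal. All statements concern exact arithmetic. If the entries have no atoms, then ties have probability zero and the way they are broken is irrelevant.
\end{remark}

\subsection{A determinant formula for the exponent}
The pivots are ratios of consecutive minors:
\begin{equation}\label{eq:det}
p_1p_2\cdots p_s=|\det A_{I_s,J_s}|.
\end{equation}
The determinant of a random matrix is roughly $\sqrt{N!}$, so the geometric mean of all the pivots is of order $\sqrt N$. This explains the exponent and gives the lower bound in Theorem \ref{thm:iid}. The difficulty is to exclude a short run of pivots far above this mean, which the full determinant would not detect. We shall bound the geometric mean of the pivots in every window of polylogarithmic length.

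\subsection{Connection to worst-case growth}\label{sub:worst}
Wilkinson \cite{Wil} proved that $g(A)\le N^{(1/4+o(1))\log N}$ for every $A$. The constant in the exponent was lowered by Bisain, Edelman and Urschel \cite{BEU}. Shah and Urschel \cite{SU} showed that the worst case is in fact quasi-polynomial, so a polynomial bound has to use randomness. Theorem \ref{thm:smooth} shows that growth of order $N^{c\log N}$ does not survive polynomially small noise.

We apply Wilkinson's argument only inside a window, where it is much cheaper. In a window of polylogarithmic length it costs a factor $e^{O((\log\log N)^2)}$, which is the factor in Theorem \ref{thm:iid}.

\subsection{Previous results on random matrices and strategy}\label{sub:previous}
The probabilistic results known to us concern other pivoting rules. Without pivoting, Sankar, Spielman and Teng \cite{SST} proved polynomial bounds for Gaussian perturbations of arbitrary matrices. For \emph{partial} pivoting, which searches only the current column, Sankar \cite{San} obtained a quasi-polynomial bound in the same setting. Huang and Tikhomirov \cite{HT} then proved a polynomial bound for Gaussian matrices. Urschel \cite{Urs} reached the exponent $1/2$ for Gaussian matrices, and also proved the bound $N^{O(1)}\epsilon^{-O(\log\log N)}$ under Gaussian noise of relative size $\epsilon$. See \cite{SY,Tre} for the upper tail. For complete pivoting on i.i.d.\ matrices, we know of no earlier improvement on the deterministic bounds.

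Partial pivoting has two features that help a probabilistic analysis. The first $s$ pivots do not depend on the later columns, and the unused rows are conditionally independent given the pivot rows. Complete pivoting has neither feature. It inspects every entry at every step, and the unused rows and columns are coupled through bilinear constraints.

Our starting point is the mechanism behind the deterministic equivalence theorem of Basak, Paquette and Zeitouni \cite[Section 2]{BPZ}. They split the singular values of a matrix at a threshold matched to the noise. The large block is inverted and is hardly affected by the noise. The small block is lifted by the noise, whatever it was before, and it has little effect on a normalized log-determinant because it has few dimensions. We apply this splitting to a pivot block. The noise is now the \emph{border}, that is, the next $m$ rows and columns to be selected. There are three steps.

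First, we show that an independent border of width proportional to $u$ reduces the number of uncontrolled singular values from $u$ to $5v$, except with probability $O(e^{-cv^2})$. Only a constant factor is lost in the natural normalization (Proposition \ref{prop:border}).

Second, the actual border is not independent of the block. However, deleting rows and columns that have not yet been selected does not change the earlier choices of the algorithm. The block therefore coincides with one which is independent of the border, at the price of a union bound over $N^{2m}$ possible borders. We can afford this with $v$ of order $\sqrt{u\log N}$, and after $O(\log\log N)$ repetitions only $O(\log N)$ singular values are left.

Third, we never estimate these last singular values. They affect only a low rank part of a window of the Schur complement, and Wilkinson's inequality absorbs their contribution to its determinant. This is why discrete entries need no separate treatment.

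Following the singular values of pivot blocks over a decreasing sequence of windows, with a union bound in each, is the scheme of \cite{HT}, which builds on \cite{San}. Truncated inverses and $\log\log N$ scales are used in \cite{Urs}. Proposition \ref{prop:border} is a relative of the Gaussian block estimates in those papers. What we add is the two-sided deletion argument, a proof of the block estimate from concentration alone, and the third step.

Section \ref{sec:select} proves the estimate on selected submatrices. Section \ref{sec:growth} turns it into a bound on the pivots and derives Theorems \ref{thm:iid} and \ref{thm:smooth}. Two deterministic lemmas are proved in Appendix \ref{sec:app}.

\subsection{Notation}
We write $[N]=\{1,\dots,N\}$. The singular values of $F$ are $\sigma_1(F)\ge\sigma_2(F)\ge\cdots$, extended by zeros. The operator and Hilbert--Schmidt norms are $\|F\|$ and $\|F\|_{\HS}$. We write $F\equiv_rF'$ if $\rank(F-F')\le r$. Thus $\sigma_r(F)\le t$ implies $F\equiv_rF'$ for some $F'$ with $\|F'\|\le t$. For an $s\times s$ matrix $F$ and an integer $u\ge0$, set
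\[
\gh_u(F):=\Big(\sum_{1\le i\le s-u}\sigma_i(F)^{-2}\Big)^{1/2}.
\]
By Lemma \ref{lem:var}, this is the least value of $\|R\|_{\HS}$ among matrices with $FR\equiv_u\Id$. For $L\ge1$, a random matrix is \emph{$L$-admissible} if it is the sum of a noise matrix and a deterministic matrix of norm at most $L$. This property passes to submatrices and transposes. Unless stated otherwise, $c,C>0$ depend only on $K$ and may change from line to line. Numbered constants do not change.

\section{Adaptively chosen submatrices}\label{sec:select}

We begin by isolating the only property of complete pivoting needed in this section.

\begin{dfn}
A \emph{selection rule} is a measurable procedure which takes a square submatrix $Y_{S^c,T^c}$ of an $N\times N$ matrix $Y$, together with its row and column labels, and returns a finite sequence of positions in it, no two in the same row or column. Let $I_s^{S,T}$ and $J_s^{S,T}$ be the sets of rows and columns of the first $s$ positions, when there are that many. We omit the superscripts if $S=T=\emptyset$. The rule is \emph{hereditary} if
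\begin{equation}\label{eq:hered}
I_s\cap S=\emptyset\ \text{ and }\ J_s\cap T=\emptyset\qquad\Longrightarrow\qquad I_s^{S,T}=I_s\ \text{ and }\ J_s^{S,T}=J_s .
\end{equation}
\end{dfn}

For any fixed $M_0$, complete pivoting applied to $M_0+Y$ is a hereditary rule. Indeed, suppose that the full and the reduced runs agree for $k<s$ steps. By \eqref{eq:schur}, the reduced Schur complement is a submatrix of the full one. Under the hypothesis of \eqref{eq:hered} it contains the next pivot of the full run. That entry is still of largest modulus and still wins every tie, so the two runs agree for one more step.

\begin{theorem}\label{thm:select}
Apply a hereditary rule to an $N\times N$ matrix $Y$ which is $L$-admissible, where $N\ge3$. Let $u$ be an integer with $C\log(2L)\log N\le u\le N$. Then, with probability at least $1-e^{-cu^2}$,
\begin{equation}\label{eq:select}
\gh_u(Y_{I_s,J_s})\le(2L)^{C\log\log N}\sqrt{N/u}
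\end{equation}
for every $s$ for which $I_s,J_s$ are defined.
\end{theorem}

The probabilistic input consists of two consequences of the Hanson--Wright inequality \cite[Theorem 2.1 and Corollary 2.4]{RV}. Let $\xi$ be a vector whose entries are as in a noise matrix, let $\Gamma\ne0$ be a fixed matrix and let $y$ be a fixed vector. Then, for $t\ge0$,
\begin{align}
\P\big(\|\Gamma\xi\|>\|\Gamma\|_{\HS}+t\big)&\le2\exp\big(-ct^2/\|\Gamma\|^2\big),\label{eq:hw1}\\
\P\big(\|\Gamma\xi-y\|<\tfrac12\|\Gamma\|_{\HS}\big)&\le2\exp\big(-c\|\Gamma\|_{\HS}^2/\|\Gamma\|^2\big).\label{eq:hw2}
\end{align}
The next lemma shows that giving up $O(v)$ singular values makes the failure probabilities exponentially small in $v^2$. For a square i.i.d.\ matrix, overcrowding estimates of this kind are in \cite{Ng}.

\begin{lemma}\label{lem:conc}
Let $Y$ be an $m\times n$ matrix which is $L$-admissible, and let $v\ge1$ be an integer. There is a constant $C_1\ge2$ such that the following hold.

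(a) Let $G$ be a fixed matrix with $n$ rows, and let $v\le m$. With probability at least $1-2e^{-mv}$,
\[
\sigma_v(YG)\le\Big(\frac1v\sum_{i\le v}\sigma_i(YG)^2\Big)^{1/2}\le C\big(\|G\|_{\HS}+L\sqrt m\,\|G\|\big).
\]

(b) Let $Q$ be a fixed $n\times d$ matrix with orthonormal columns, where $v\le d$ and $m\ge C_1d\log(2L)$. With probability at least $1-4e^{-cmv}$, we have $\sigma_{d-v+1}(YQ)\ge\sqrt m/4$.

(c) Let $V$ be a fixed $n\times m$ matrix with orthonormal columns, and let $v\ge C_1\log(2m)$. With probability at least $1-e^{-cv^2}$, we have $\gh_{2v}(YV)\le2\sqrt{m/v}$.
\end{lemma}

\begin{proof}
Write $Y=M+X$, with $\|M\|\le L$ and $X$ a noise matrix. Recall that any subset of the unit ball of a $D$-dimensional normed space contains an $\varepsilon$-net of cardinality at most $(1+2/\varepsilon)^D$.

(a) Take a $\frac12$-net of the operator norm unit ball of $m\times v$ matrices, of size at most $5^{mv}$. For $W$ in the net, the linear map $X\mapsto W^{\mathsf T}XG$ has Hilbert--Schmidt norm at most $\sqrt v\|G\|_{\HS}$ and operator norm at most $\|G\|$. By \eqref{eq:hw1},
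\[
\|W^{\mathsf T}XG\|_{\HS}\le\sqrt v\,\|G\|_{\HS}+C\sqrt{mv}\,\|G\|
\]
except with probability $2e^{-3mv}$. Hence this holds on the whole net with probability at least $1-2e^{-mv}$. The left side is a seminorm in $W$, so on the unit ball it is at most twice its maximum over the net. Also $\|W^{\mathsf T}MG\|_{\HS}\le L\sqrt v\|G\|$ on the unit ball. Now take for $W$ the first $v$ left singular vectors of $YG$.

(b) By (a) with $G=Q$, and since $d\le m$, outside an event of probability $2e^{-mv}$ we have, for all $d\times v$ matrices $\Delta$,
\[
\|YQ\Delta\|_{\HS}\le\|\Delta\|\Big(\sum_{i\le v}\sigma_i(YQ)^2\Big)^{1/2}\le C'L\sqrt{mv}\,\|\Delta\|,
\]
where $C'\ge1$ depends only on $K$. Take a $(4C'L)^{-1}$-net of the set of $d\times v$ matrices with orthonormal columns. Its size is at most $(9C'L)^{dv}$. For $W$ in the net, the map $X\mapsto XQW$ has Hilbert--Schmidt norm $\sqrt{mv}$ and operator norm $1$. By \eqref{eq:hw2}, $\|YQW\|_{\HS}\ge\frac12\sqrt{mv}$ except with probability $2e^{-cmv}$. If $C_1$ is large enough, the union bound over the net only halves $c$. It follows that $\|YQW\|_{\HS}\ge\frac14\sqrt{mv}$ for every $W$ with orthonormal columns. Take for $W$ the last $v$ right singular vectors of $YQ$.

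(c) We may assume $m>2v$. The rows $y_1,\dots,y_m$ of $YV$ are independent. By \eqref{eq:hw2}, each is within distance less than $\sqrt v/2$ of a given subspace of $\R^m$ of codimension at least $v$ with probability at most $2e^{-cv}$.

Start from the list $y_1,\dots,y_{m-v}$. As long as some row of the list is at distance less than $\sqrt v/2$ from the span of the others, remove one such row. Suppose that $i_1,\dots,i_v$ are the first $v$ indices removed. Then, for each $l$, the row $y_{i_l}$ is at distance less than $\sqrt v/2$ from the span of the rows indexed by $[m-v]\setminus\{i_1,\dots,i_l\}$. For a fixed sequence of indices, expose first the rows outside the sequence and then $y_{i_v},\dots,y_{i_1}$ in this order. This bounds the probability by $(2e^{-cv})^v$. There are at most $m^v$ sequences. So, if $C_1$ is large, the probability of $v$ or more removals is at most $e^{-cv^2/2}$.

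Otherwise at least $m-2v$ rows remain, each at distance at least $\sqrt v/2$ from the span of the others. The vectors of the dual basis, taken in the span of these rows, have lengths equal to the reciprocals of these distances. Use them as the corresponding columns of an $m\times m$ matrix $R$, and set the other columns to zero. Then $\|R\|_{\HS}^2\le4m/v$, and $YVR-\Id$ vanishes in every remaining row. Thus $YVR\equiv_{2v}\Id$, and Lemma \ref{lem:var} applies.
\end{proof}

We now add a random border to a fixed matrix. Set
\[
b:=\lceil2C_1\log(2L)\rceil,\qquad\text{so that}\qquad 2\le b\le CL.
\]

\begin{proposition}\label{prop:border}
Let $F$ be a fixed $s\times s$ matrix with $\gh_u(F)\le H$, where $u\ge1$ and $H\ge1$. Put $m=bu$ and
\[
Z:=\begin{pmatrix}F_1\\ Y_2\end{pmatrix},\qquad F_1:=\begin{pmatrix}F&Y_1\end{pmatrix},
\]
where $Y_1$ and $Y_2$ are independent $L$-admissible matrices of sizes $s\times m$ and $m\times(s+m)$. There is a constant $C_2\ge2$ such that, for every integer $v$ with $C_1\log(2m)\le v\le u$,
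\[
\P\Big(\gh_{5v}(Z)>C_2L^3H\sqrt{u/v}\Big)\le9e^{-cv^2}.
\]
\end{proposition}

\begin{proof}
We construct a right inverse of $Z$ modulo rank $5v$.

\emph{Splitting $F$.} Let $d=\min(s,2u)$. Let the columns of $Q$ be the left singular vectors of $F$ for its $d$ smallest singular values. Let $R$ be obtained by inverting the other singular values only. Then
\begin{equation}\label{eq:split}
FR=\Id-QQ^{\mathsf T},\qquad\|R\|_{\HS}\le H,\qquad\|R\|\le H/\sqrt u .
\end{equation}
The last bound is trivial if $s\le2u$, since then $R=0$. Otherwise it follows from $u\,\sigma_{s-2u}(F)^{-2}\le\gh_u(F)^2$.

\emph{Adding the columns.} The new columns lift the small block. By Lemma \ref{lem:conc}(b) applied to $Y_1^{\mathsf T}$, except with probability $4e^{-cmv}$ there is an $m\times d$ matrix $R'$ with
\[
Q^{\mathsf T}Y_1R'\equiv_v\Id,\qquad\|R'\|\le4/\sqrt m,\qquad\|R'\|_{\HS}\le4\sqrt{2/b}.
\]
(If $d<v$, take $R'=0$.) By Lemma \ref{lem:conc}(a) applied to $Y_1^{\mathsf T}$ and $G=R^{\mathsf T}$, except with probability $2e^{-mv}$ there is a matrix $E\equiv_vRY_1$ with $\|E\|\le CL\sqrt b\,H$. Define
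\[
R_1:=\begin{pmatrix}R-ER'Q^{\mathsf T}\\ R'Q^{\mathsf T}\end{pmatrix}.
\]
Replacing $E$ by $RY_1$ and using \eqref{eq:split}, we find
\[
F_1R_1\equiv_v\Id-QQ^{\mathsf T}+QQ^{\mathsf T}Y_1R'Q^{\mathsf T}\equiv_v\Id .
\]
Together with the bounds on $R$, $R'$ and $E$, this gives
\begin{equation}\label{eq:half}
F_1R_1\equiv_{2v}\Id,\qquad\|R_1\|_{\HS}\le CLH,\qquad\|R_1\|\le CLH/\sqrt u .
\end{equation}

\emph{Adding the rows.} Condition on a value of $Y_1$ for which \eqref{eq:half} holds. The kernel of $F_1$ has dimension at least $m$, so there is a matrix $V$ with $m$ orthonormal columns and $F_1V=0$. Apply parts (a) and (c) of Lemma \ref{lem:conc} to $Y_2$. Except with probability $2e^{-mv}+e^{-cv^2}$, there are matrices $E_1$ and $R''$ with
\[
E_1\equiv_vY_2R_1,\qquad\|E_1\|\le CL^2\sqrt b\,H,
\]
\[
Y_2VR''\equiv_{2v}\Id,\qquad\|R''\|_{\HS}\le2\sqrt{bu/v}.
\]
Define $R_2:=\begin{pmatrix}R_1-VR''E_1&VR''\end{pmatrix}$. The first $s$ rows of $ZR_2-\Id$ form the matrix $\begin{pmatrix}F_1R_1-\Id&0\end{pmatrix}$, of rank at most $2v$. The last $m$ rows form
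\[
\begin{pmatrix}Y_2R_1-E_1&0\end{pmatrix}+(\Id-Y_2VR'')\begin{pmatrix}E_1&-\Id\end{pmatrix},
\]
of rank at most $3v$. Hence $ZR_2\equiv_{5v}\Id$. Moreover,
\[
\|R_2\|_{\HS}\le\|R_1\|_{\HS}+\|R''\|_{\HS}\,(\|E_1\|+1)\le CbL^2H\sqrt{u/v}.
\]
Since $b\le CL$ and $m\ge v$, the claim follows from Lemma \ref{lem:var}.
\end{proof}

It remains to iterate Proposition \ref{prop:border} along the selected blocks.

\begin{proof}[Proof of Theorem \ref{thm:select}]
Let $j_*=\lceil\log_2\log_2N\rceil$, and define the scales
\[
u_j:=\big\lfloor u\,(N/u)^{2^{-j}}\big\rfloor\quad(0\le j\le j_*),\qquad u_{j_*+1}:=u.
\]
They are non-increasing, with $u_0=N$, $u\le u_{j_*}\le2u$ and $u_{j+1}^2\ge uu_j/4$. For $j\le j_*$ put $m_j=bu_j$ and $v_j=\lfloor u_{j+1}/5\rfloor$. If the constant in the hypothesis on $u$ is large enough, then
\begin{equation}\label{eq:scales}
v_j\ge u_{j+1}/10,\qquad v_j^2\ge uu_j/400,\qquad C_1\log(2m_j)\le v_j\le u_j .
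\end{equation}
Let $H_j:=(4C_2L^3)^j\sqrt{N/u_j}\ge1$, and let $\Omega_j$ be the event that $\gh_{u_j}(Y_{I_s,J_s})\le H_j$ for all $s$. The event $\Omega_0$ is certain. We claim that
\begin{equation}\label{eq:step}
\P(\Omega_j\setminus\Omega_{j+1})\le9N^{2m_j+1}e^{-cv_j^2}.
\end{equation}
Fix $s\le N$. We bound the probability that $\Omega_j$ holds while $\gh_{u_{j+1}}(Y_{I_s,J_s})>H_{j+1}$.

Suppose first that $s\le m_j$. For fixed sets $S,T$ of size $s$, Lemma \ref{lem:conc}(c) with $V=\Id$ gives
\[
\gh_{u_{j+1}}(Y_{S,T})\le\gh_{2v_j}(Y_{S,T})\le2\sqrt{N/v_j}\le H_{j+1},
\]
except with probability $e^{-cv_j^2}$. There are at most $N^{2m_j}$ such pairs.

Suppose next that $s>m_j$, and let $s'=s-m_j$. For fixed sets $S,T$ of size $m_j$, write $I=I_{s'}^{S,T}$ and $J=J_{s'}^{S,T}$. Let $\mathcal B_{S,T}$ be the event that these sets are defined and
\[
\gh_{u_j}(Y_{I,J})\le H_j,\qquad\gh_{u_{j+1}}(Y_{I\cup S,J\cup T})>H_{j+1}.
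\]
Condition on $Y_{S^c,T^c}$. This fixes $I$, $J$ and $Y_{I,J}$, while $Y_{I,T}$ and $Y_{S,J\cup T}$ remain independent and $L$-admissible. By \eqref{eq:scales} we have $C_2L^3H_j\sqrt{u_j/v_j}\le H_{j+1}$. Since $5v_j\le u_{j+1}$, Proposition \ref{prop:border} gives $\P(\mathcal B_{S,T})\le9e^{-cv_j^2}$.

On the event that we are estimating, take $S=I_s\setminus I_{s'}$ and $T=J_s\setminus J_{s'}$. By \eqref{eq:hered}, $I=I_{s'}$ and $J=J_{s'}$, and so $\mathcal B_{S,T}$ occurs. Summing over all pairs $S,T$, and then over $s$, proves \eqref{eq:step}.

By \eqref{eq:scales}, the right side of \eqref{eq:step} is at most $\exp(5bu_j\log N-cuu_j/400)$. Since $u$ exceeds a large multiple of $b\log N$, this is at most $e^{-cu^2/800}$. Summing over $j\le j_*$ and decreasing $c$, we obtain $\P(\Omega_{j_*+1})\ge1-e^{-cu^2}$. Finally, $(4C_2L^3)^{j_*+1}\le(2L)^{C\log\log N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blocks}]
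For $2\le i\le s$ and $u=\lfloor i/2\rfloor$, the $i$-th smallest singular value of an $s\times s$ matrix $F$ is at least $\sqrt u/\gh_u(F)$. Apply Theorem \ref{thm:select} with $L=1$, and sum the failure probabilities over all $u\ge C\log N$.
\end{proof}

\section{From singular values to pivots}\label{sec:growth}

In our general bound, the deterministic part of the matrix may have a few singular values of arbitrary size.

\begin{theorem}\label{thm:growth}
Let $A=M+X$, where $X$ is an $N\times N$ noise matrix, $N\ge3$, and $M$ is deterministic. Let $L\ge1$ and the integer $u$ satisfy
\[
\sigma_{u+1}(M)\le L,\qquad C\log(2L)\log N\le u\le N.
\]
Then, with probability at least $1-e^{-cu^2}$,
\[
g(A)\le\sqrt N\,(2L)^{C\log\log N}\,e^{C\log^2u}.
\]
\end{theorem}

We derive the applications first, and prove Theorem \ref{thm:growth} in subsection \ref{sub:proof}.

\subsection{Applications}
Note that multiplying $A$ by a nonzero scalar does not change $g(A)$.

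\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Apply Theorem \ref{thm:growth} to $N^\gamma M_N+X_N$, with $L=N^\gamma$ and $u$ a large multiple of $\log^2N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
Constants here depend on the law of the entries, which we rescale to have variance one. Then $A_N=M+X$ with $\rank M\le1$, and Theorem \ref{thm:growth} applies with $L=1$.

The choice $u=\lceil\log^2N\rceil$ gives the upper bound in a), with failure probability at most $e^{-c\log^4N}$. By Lemma \ref{lem:wil} we always have $g(A_N)\le e^{C\log^2N}$, so the upper bound also holds for the expectation. For b), take $u=\lfloor e^{c'\sqrt{\log N}}\rfloor$ with $c'>0$ small in terms of $\alpha$.

We turn to the lower bound. For $n\in[N]$, let $\delta_n$ be the distance from row $N-n+1$ of $A_N$ to the span of the preceding rows, so that $|\det A_N|=\prod_n\delta_n$. This span has codimension at least $n$. By \eqref{eq:hw2}, with probability at least $1-1/N$ we have $\delta_n\ge\sqrt n/2$ for all $n>n_0:=\lceil C\log N\rceil$.

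For $n\le n_0$ we use $\delta_n\ge\sigma_N(A_N)$ and the following result of Tao and Vu \cite[Theorem 2.1]{TV}. If $X$ has i.i.d.\ entries of finite nonzero variance, and $M$ is deterministic with $\|M\|\le N^{O(1)}$, then there is a constant $B$ such that $\P(\sigma_N(M+X)\le N^{-B})=O(1/N)$. Hence, with probability $1-O(1/N)$ and for large $N$, \eqref{eq:det} gives
\[
\max_kp_k\ge|\det A_N|^{1/N}\ge\tfrac12\,(N!)^{1/(2N)}\,N^{-(B+1)n_0/N}\ge\tfrac14\sqrt N .
\]
The sub-Gaussian tail gives $p_1\le C\sqrt{\log N}$ with probability at least $1-1/N$. This proves the lower bound in a), and the lower bound for the expectation follows from it.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}: windows of the Schur complement}\label{sub:proof}
Write $M=M_0+M_1$ with $\rank M_0\le u$ and $\|M_1\|\le L$. Put $Y=M_1+X$, which is $L$-admissible, so that $A=M_0+Y$. Let $H\ge1$ be the right side of \eqref{eq:select}, and let $m=16u$. Whenever the algorithm performs at least $s+m$ steps, define the $m\times m$ \emph{window}
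\[
\Sigma_s:=\big(A^{(s)}\big)_{I_{s+m}\setminus I_s,\;J_{s+m}\setminus J_s}.
\]
By \eqref{eq:det} and the Schur complement formula,
\begin{equation}\label{eq:window}
|\det\Sigma_s|=p_{s+1}\cdots p_{s+m}.
\end{equation}
The following lemma controls half of the singular values of every window.

\begin{lemma}\label{lem:window}
With probability at least $1-e^{-cu^2}$, every window satisfies
\[
\sigma_{m/2+1}(\Sigma_s)\le CL^2mH.
\]
\end{lemma}

\begin{proof}
Fix $s$ and sets $S,T$ of size $m$, and condition on $Y_{S^c,T^c}$. Suppose that $I=I_s^{S,T}$ and $J=J_s^{S,T}$ are defined, and that $\gh_u(Y_{I,J})\le H$. Choose $R$ with $Y_{I,J}R\equiv_u\Id$ and $\|R\|_{\HS}\le H$. We apply Lemma \ref{lem:conc}(a) with $v=u$ to the three independent blocks of the border in turn:
\begin{itemize}
\item $RY_{I,T}\equiv_uE$ for some $E$ with $\|E\|\le CL\sqrt m\,H$. As $E$ has $m$ columns, $\|E\|_{\HS}\le\sqrt m\,\|E\|$.
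\item Conditionally on $Y_{I,T}$, we have $Y_{S,J}E\equiv_uE'$ with $\|E'\|\le CL^2mH$.
\item $Y_{S,T}\equiv_uE''$ with $\|E''\|\le CL\sqrt m$.
\end{itemize}
Thus, except with probability $6e^{-mu}$,
\begin{equation}\label{eq:lowrank}
\sigma_{3u+1}\big(Y_{S,T}-Y_{S,J}RY_{I,T}\big)\le CL^2mH.
\end{equation}
Since $u\ge C\log N$, the union bound over the at most $N^{2m+1}$ triples $(s,S,T)$ leaves a failure probability of at most $e^{-u^2}$.

Now work outside this exceptional event and outside that of Theorem \ref{thm:select}, applied to complete pivoting on $M_0+Y$. Given a window $\Sigma_s$, let $S$ and $T$ be its sets of rows and columns. By \eqref{eq:hered} we have $I=I_s$ and $J=J_s$, so \eqref{eq:lowrank} holds. Each submatrix of $A$ differs from the corresponding submatrix of $Y$ by rank at most $u$. In particular $A_{I,J}R\equiv_{2u}\Id$. The pivot block $A_{I,J}$ is invertible, and therefore $(A_{I,J})^{-1}\equiv_{2u}R$. By \eqref{eq:schur},
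\[
\Sigma_s\equiv_{5u}Y_{S,T}-Y_{S,J}RY_{I,T}.
\]
Since $3u+5u=m/2$, the lemma follows from \eqref{eq:lowrank}.
\end{proof}

We have no probabilistic control of the other $m/2$ singular values. The pivoting rule bounds them in terms of the largest pivot, and this is enough.

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Each entry of $A$ satisfies $\E A_{ij}^2\ge1$ and $\E A_{ij}^4\le C(\E A_{ij}^2)^2$. By the Paley--Zygmund inequality and independence, $p_1\ge1/2$ except with probability $e^{-cN^2}\le e^{-cu^2}$. Assume this, as well as the conclusion of Lemma \ref{lem:window}. Let $p_k$ be the largest pivot, and let $\gw(\cdot)$ be as in Lemma \ref{lem:wil}.

If $k<m$, that lemma gives $g(A)\le\sqrt m\,\gw(m)\le e^{C\log^2u}$.

If $k\ge m$, take $s=k-m$. The entries of $\Sigma_s$ have modulus at most $p_{s+1}\le p_k$, so $\|\Sigma_s\|\le mp_k$. We use this bound for the first $m/2$ singular values, and Lemma \ref{lem:window} for the others. By \eqref{eq:window} and Lemma \ref{lem:wil},
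\[
p_k\le\gw(m)\,|\det\Sigma_s|^{1/m}\le\gw(m)\,(mp_k)^{1/2}\,(CL^2mH)^{1/2}.
\]
Hence $p_k\le CL^2m^2\gw(m)^2H$. Dividing by $p_1\ge1/2$, and recalling the values of $H$ and $m$, gives the stated bound.
\end{proof}

\appendix
\section{Two deterministic facts}\label{sec:app}

The first fact lets us estimate $\gh_u$ by exhibiting an approximate inverse.

\begin{lemma}\label{lem:var}
For an $s\times s$ matrix $F$ and an integer $u\ge0$,
\[
\gh_u(F)=\min\{\|R\|_{\HS}:\ FR\equiv_u\Id\},
\]
with the convention $\min\emptyset=\infty$.
\end{lemma}

\begin{proof}
Both sides vanish if $u\ge s$, so let $u<s$. If $\gh_u(F)<\infty$, inverting the $s-u$ largest singular values gives a matrix $R$ with $FR\equiv_u\Id$ and $\|R\|_{\HS}=\gh_u(F)$. Conversely, suppose that $FR\equiv_u\Id$. Let $Q$ have $s-u$ orthonormal columns in the kernel of $FR-\Id$. Then $RQ$ is a right inverse of $Q^{\mathsf T}F$. The pseudoinverse has the least Hilbert--Schmidt norm among right inverses, and $\sigma_i(Q^{\mathsf T}F)\le\sigma_i(F)$. Therefore
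\[
\gh_u(F)^2\le\sum_{i\le s-u}\sigma_i(Q^{\mathsf T}F)^{-2}\le\|RQ\|_{\HS}^2\le\|R\|_{\HS}^2.\qedhere
\]
\end{proof}

The second fact is Wilkinson's argument \cite{Wil}, arranged so that it compares a pivot with a geometric mean.

\begin{lemma}\label{lem:wil}
Let
\[
\gw(m):=\prod_{j=2}^mj^{1/(2j-2)}\le Ce^{\frac14\log^2m}.
\]
If complete pivoting performs at least $k$ steps, then for $1\le m\le k$,
\[
p_k\le\gw(m)\,(p_{k-m+1}\cdots p_k)^{1/m}.
\]
Moreover, $p_k\le\sqrt k\,\gw(k)\,p_1$.
\end{lemma}

\begin{proof}
For $j\le k$, let $q_j=\log p_{k-j+1}$ and $a_j=(q_1+\dots+q_j)/j$. The product $p_{k-j+1}\cdots p_k$ is the modulus of a $j\times j$ minor of $A^{(k-j)}$, whose entries have modulus at most $p_{k-j+1}$. Hadamard's inequality gives $a_j\le q_j+\frac12\log j$. Hence, for $j\ge2$,
\[
(j-1)a_{j-1}=ja_j-q_j\le(j-1)a_j+\tfrac12\log j .
\]
Dividing by $j-1$ and summing over $2\le j\le m$ yields $q_1=a_1\le a_m+\log\gw(m)$, which is the first claim. The second follows by taking $m=k$ and using $a_k\le\log p_1+\frac12\log k$. The bound on $\gw(m)$ follows by comparing $\sum_{j\le m}(\log j)/(j-1)$ with an integral.
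\end{proof}

\begin{thebibliography}{99}

\bibitem{BPZ} A.~Basak, E.~Paquette and O.~Zeitouni, Regularization of non-normal matrices by Gaussian noise -- the banded Toeplitz and twisted Toeplitz cases, \emph{Forum Math. Sigma} \textbf{7} (2019), e3.

\bibitem{BEU} A.~Bisain, A.~Edelman and J.~Urschel, A new upper bound for the growth factor in Gaussian elimination with complete pivoting, \emph{Bull. London Math. Soc.} \textbf{57} (2025), 1369--1387.

\bibitem{HT} H.~Huang and K.~Tikhomirov, Average-case analysis of the Gaussian elimination with partial pivoting, arXiv:2206.01726.

\bibitem{Ng} H.~H.~Nguyen, Random matrices: overcrowding estimates for the spectrum, \emph{J. Funct. Anal.} \textbf{275} (2018), 2197--2224.

\bibitem{RV} M.~Rudelson and R.~Vershynin, Hanson--Wright inequality and sub-gaussian concentration, \emph{Electron. Commun. Probab.} \textbf{18} (2013), no.~82.

\bibitem{San} A.~Sankar, \emph{Smoothed analysis of Gaussian elimination}, Ph.D. thesis, MIT, 2004.

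\bibitem{SST} A.~Sankar, D.~A.~Spielman and S.-H.~Teng, Smoothed analysis of the condition numbers and growth factors of matrices, \emph{SIAM J. Matrix Anal. Appl.} \textbf{28} (2006), 446--476.

\bibitem{SU} R.~Shah and J.~Urschel, Entry growth in Gaussian elimination, arXiv:2608.19189.

\bibitem{SY} D.~A.~Spielman and X.~Yu, Large growth happens: Gaussian elimination with partial pivoting on random matrices, arXiv:2610.08701.

\bibitem{TV} T.~Tao and V.~Vu, Random matrices: the circular law, \emph{Commun. Contemp. Math.} \textbf{10} (2008), 261--307.

\bibitem{Tre} L.~N.~Trefethen, Instability of Gaussian elimination is exponentially rare (proof of partial result), arXiv:2610.04761.

\bibitem{TS} L.~N.~Trefethen and R.~S.~Schreiber, Average-case stability of Gaussian elimination, \emph{SIAM J. Matrix Anal. Appl.} \textbf{11} (1990), 335--360.

\bibitem{Urs} J.~Urschel, On the growth factor of random matrices, arXiv:2610.06785.

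\bibitem{Wil} J.~H.~Wilkinson, Error analysis of direct methods of matrix inversion, \emph{J. ACM} \textbf{8} (1961), 281--330.

\end{thebibliography}

\end{document}
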